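\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,bottom=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zo}{\Z_{\mathrm{odd}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bU}{\mathbf{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Orbitally stable breathers]{Orbitally stable breathers for a semilinear Klein--Gordon equation with a potential}
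\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35L71, 35B35; Secondary: 35B10, 34A55}
\keywords{semilinear wave equation, breather solutions, orbital stability, inverse spectral theory}

\begin{abstract}
We consider $u_{tt}-u_{xx}+q(x)u=f(x,u)$ on the line, where $f$ is odd and analytic in $u$, compactly supported in $x$, and has a non-degenerate cubic leading term. We construct potentials $q$ such that for every such $f$ the equation has uncountably many orbitally stable breathers. Stability holds in the energy norm, for all positive times, under localized perturbations. Moreover, every small localized solution converges locally to a breather or to zero, and for an open set of data the limit is not zero. The potentials have any prescribed finite smoothness, can be arbitrarily close to $1$, and may tend to $1$ at infinity. They come from inverse spectral theory: all odd harmonics of a whole Cantor set of frequencies are placed in spectral gaps, or at flat zeros of the spectral density. An oscillation may radiate at other frequencies, but we show that it cannot drift across a frequency of the Cantor set.
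\end{abstract}

\maketitle

\section{Introduction and results}

This paper is about the long-time behaviour of real-valued solutions of
\begin{equation}\label{eq}
u_{tt}-u_{xx}+q(x)u=f(x,u)\quad\text{in }\R\times\R .
\end{equation}
The potential $q$ is bounded and lies in one of the classes (Q1), (Q2) below. The model nonlinearity is $f(x,u)=\pm\Gamma(x)u^3$ with a compactly supported $\Gamma\geq0$, $\Gamma\not\equiv0$. A \emph{breather} is a solution of finite energy that is periodic and non-constant in time. Breathers are known to exist in several heterogeneous media, but to our knowledge none of them has been proved stable. Chirilus-Bruckner, Cuevas-Maraver and Kevrekidis \cite{CCK} found numerically that the breathers of \cite{BCLS} are generically unstable, and raised the problem of identifying a heterogeneous continuum wave equation with stable ones. We solve this problem for \eqref{eq}.

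\medskip

Our starting point is the idea behind the existence theorem of Hirsch and Reichel \cite{HR}, see also \cite{BCLS,CW}. One admits only the odd harmonics $k\omega$ of the basic frequency and designs the medium, if necessary by inverse spectral theory, so that all of them miss the spectrum. For stability one frequency is not enough, because a perturbation changes the amplitude and hence the frequency. An interval of frequencies is too much, because its odd multiples cover a half-line. We therefore protect a thin set of frequencies.

Fix $\omega_0\in(\frac12,1)$ and a compact set $\mc C\subset[\frac12,1)$. We call $\mc C$ \emph{thin} if, for every $\beta>0$, it can be covered by $O(h^{-\beta})$ intervals of length $h$ as $h\to0$. With $L=-\frac{d^2}{dx^2}+q(x)$ acting in $L^2(\R)$ the two classes are:
\begin{itemize}
\item[(Q1)] $k^2\omega^2\notin\spec L$ for all $\omega\in\mc C$ and all odd $k\geq3$,
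\item[(Q2)] $q(x)\to1$ as $|x|\to\infty$.
\end{itemize}
In (Q2) the role of the gaps will be played by zeros of infinite order of the spectral density. In both classes our operators have the simple eigenvalue $\omega_0^2$, no other eigenvalue, and no other spectrum below $1$. We write $\varphi>0$ for the normalized eigenfunction and $P$ for the orthogonal projection onto $\varphi^\perp$. The assumptions on $f$ are:
\begin{itemize}
\item[(H1)] $f(x,u)=\sum_{j\geq1}\Gamma_j(x)u^{2j+1}$ for $|u|\leq\rho_0$, where the $\Gamma_j$ are real, vanish outside a compact interval $J$, and $\sum_j\|\Gamma_j\|_{L^\infty}\rho_0^{2j+1}<\infty$ for some $\rho_0>0$,
\item[(H2)] $\int_\R\Gamma_1\varphi^4\,dx\neq0$.
\end{itemize}

Let $\mc E=H^1(\R)\times L^2(\R)$ and $\bu(t)=(u(t),u_t(t))$. By conservation of energy, small data in $\mc E$ give global solutions with $\|\bu(t)\|_{\mc E}\leq C\|\bu(0)\|_{\mc E}$. We measure the localization of data by the decay of the linear wave they generate.

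\begin{Definition}\label{defX}
Let $\sigma>0$. For $\mathbf v=(v_0,v_1)\in\mc E$ put $w_{\mathbf v}(t)=\cos(t\sqrt L)Pv_0+L^{-1/2}\sin(t\sqrt L)Pv_1$. The space $X$ consists of all $\mathbf v$ with
$$
\|\mathbf v\|_X=\|\mathbf v\|_{\mc E}+\int_0^\infty(1+t)^\sigma\|w_{\mathbf v}(t)\|_{L^2(J)}\,dt<\infty .
$$
A breather $U$ is \emph{orbitally stable} if for every $\eta>0$ there is $\delta>0$ such that every solution with $\|\bu(0)-\bU(0)\|_X\leq\delta$ satisfies
$$
\inf_{\tau\in\R}\|\bu(t)-\bU(\tau)\|_{\mc E}\leq\eta\quad\text{for all }t\geq0 .
$$
\end{Definition}

For our potentials $X$ contains the breathers and all compactly supported data of finite energy. On data supported in a fixed bounded interval the norms of $X$ and $\mc E$ are equivalent (Lemma~\ref{compactdata}). The main result is the following.

\begin{Theorem}\label{main}
Let $r\geq1$ be an integer and let $\mc C$ be thin. Each of the classes (Q1), (Q2) contains an even potential $q\in C^r_b(\R)$, with the spectral properties named above, such that the following holds with some $\sigma>0$ for every $f$ satisfying (H1), (H2).

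There are $a_1,\eps_0,C_0>0$, a continuous strictly monotone function $\omega$ on $[0,a_1]$ with $\omega(0)=\omega_0$, and a closed set $\mc B\subset[0,a_1]$ containing $0$ and $\mc A:=\omega^{-1}(\mc C)$, with these properties.
\begin{itemize}
\item[(i)] For $a\in\mc B\setminus\{0\}$ equation \eqref{eq} has a breather $U_a\in C^\infty(\R;H^2(\R))$ of period $2\pi/\omega(a)$ with $\|U_a(t)-a\cos(\omega(a)t)\varphi\|_{H^2}\leq C_0a^3$. We set $U_0=0$.
\item[(ii)] If $a\in\mc B$ is sufficiently small and is the limit of a strictly increasing sequence in $\mc A$, then $U_a$ is orbitally stable.
\item[(iii)] If $\|\bu(0)\|_X\leq\eps\leq\eps_0$, there is $a_\infty\in\mc B$ such that for every bounded interval $I$
$$
\inf_{\tau\in\R}\|u(t)-U_{a_\infty}(\tau)\|_{L^\infty(I)}\to0\quad\text{as }t\to\infty .
$$
With $a_0=\bigl(\langle u(0),\varphi\rangle^2+\omega_0^{-2}\langle u_t(0),\varphi\rangle^2\bigr)^{1/2}$ we have $a_\infty\leq a_0+C_0\eps^3$, and $a_\infty\geq a_*$ for every $a_*\in\mc A$ with $a_*\leq a_0-C_0\eps^3$.
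\end{itemize}
\end{Theorem}

\begin{Remark}\label{rem}
(i) The potential does not depend on $f$. Focusing and defocusing nonlinearities are both allowed, and the perturbations need no symmetry.\\
(ii) Given $\eta>0$, we can achieve $\|q-1\|_{C^r}\leq\eta$ if $\omega_0$ is close enough to $1$.\\
(iii) The theorem has three limitations. The potentials are specially constructed, so nothing follows for the periodic media of \cite{BCLS,HR}. The nonlinearity has compact support in $x$. The perturbations must be small in $X$, and we do not claim stability under all perturbations that are small in $\mc E$.
\end{Remark}

A concrete thin set is, for small $c>0$,
\begin{equation}\label{cantor}
\mc C=\Bigl\{\omega_0+c\sum_{j\geq1}d_j4^{-j^2}:d_j\in\{-1,0,1\}\Bigr\}\cup\bigl\{\omega_0\pm ce^{-\sqrt j}:j\geq1\bigr\}.
\end{equation}

\begin{Corollary}\label{cor}
Let $\mc C$ be given by \eqref{cantor} and $q,f$ be as in Theorem~\ref{main}. Then \eqref{eq} has uncountably many orbitally stable breathers in every neighbourhood of $0$. In Theorem~\ref{main}(iii) one has $a_\infty=(1+o(1))a_0+O(\eps^3)$ as $\eps\to0$, and $a_\infty>0$ on the open set of data with $\|\bu(0)\|_X<\eps_0$ and $a_0>C_0\|\bu(0)\|_X^3$.
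\end{Corollary}

For real Klein--Gordon equations the usual fate of a small oscillation is to decay. Sigal \cite{Si} showed that periodic solutions of the linear equation generically do not survive a nonlinear perturbation. Soffer and Weinstein \cite{SW} proved, for short-range potentials in $\R^3$ and under a Fermi golden rule condition, that the bound state passes its energy to the continuous spectrum. See \cite{BC} for several bound states and \cite{KMM} for small odd solutions on the line. In Corollary~\ref{cor}, by contrast, the bound state keeps almost all of its amplitude forever.

Breathers in homogeneous media are exceptional \cite{Dz}. In periodic media they were constructed in \cite{BCLS,HR}, on a periodic graph in \cite{MRS}, and in locally perturbed periodic media with decaying nonlinearities in \cite{HOR}. Weakly localized ones exist in higher dimensions \cite{MS}. These are existence results. Orbital stability of breathers is known for the integrable modified Korteweg--de Vries and sine-Gordon equations \cite{AM,MP}. The closest result without integrability is Bambusi's asymptotic stability theorem for lattices \cite{Ba}. There the linear spectrum is bounded, so that breathers exist for an interval of frequencies. This fails for \eqref{eq}.

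\medskip

We replace the interval of breathers by an interval of periodic \emph{profiles} which are allowed to radiate. A solution follows these profiles, and its amplitude obeys $\dot a\approx-p(a)$ up to memory terms. The loss rate $p\geq0$ vanishes to infinite order on $\mc A$. The amplitude therefore approaches a point of $\mc A$ so slowly that the radiation emitted earlier has left before it could push the amplitude across. The profiles are related to the quasibreathers of the physics literature \cite{FFGR} and to the refined profiles of \cite{CM}. That zeros of the coupling to the continuous spectrum can suppress radiation was observed in \cite{KK}. Obtaining bounded potentials as limits of reflectionless ones by means of trace formulas goes back to \cite{Cr,Ma}.

\medskip

Section~\ref{sec:pot} contains the construction of the potentials and Section~\ref{sec:L} the decay properties of $L$. The resolvent estimate behind them, Theorem~\ref{res}, is proved in Section~\ref{sec:res}. Profiles and breathers are constructed in Section~\ref{sec:prof}. In Section~\ref{sec:dyn} we study the amplitude and prove the main results. Two routine arguments are in the Appendix. We write $\Zo=2\Z+1$, and $C,A$ denote constants that may change from line to line.

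\section{Construction of the potentials}\label{sec:pot}

Let $G(\lambda;x,y)$ be the kernel of $(L-\lambda)^{-1}$, let $g(\lambda)=G(\lambda;0,0)$, and put $E_0=\omega_0^2$. We are going to prescribe the argument of $g$ on the real axis.

\subsection{Potentials with a prescribed Green's function}

We use the following classical facts on finite-gap potentials, see \cite[Chapter~1]{GH} and \cite[Chapter~8]{Le}. The potential is even because its Dirichlet data at $x=0$ lie at the ends of the gaps.

\begin{Theorem}\label{finitegap}
Let $E_0<E_1^-<E_1^+<\dots<E_n^-<E_n^+$. There are an even $q\in C_b^\infty(\R)$ and functions $\mu_j(x)\in[E_j^-,E_j^+]$ with $\mu_j(0)=E_j^+$ such that
$$
G(\lambda;x,x)=\frac1{2\sqrt{E_0-\lambda}}\prod_{j=1}^n\frac{\mu_j(x)-\lambda}{\sqrt{(E_j^--\lambda)(E_j^+-\lambda)}}\quad\text{for }\lambda<E_0 .
$$
For $l\geq1$ the function $\tilde q=q-E_0$ satisfies the trace formula
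\begin{equation}\label{trace}
c_l\,\tilde q^{(2l-2)}+P_l\bigl(\tilde q,\dots,\tilde q^{(2l-4)}\bigr)=\sum_{j=1}^n\Bigl((E_j^--E_0)^l+(E_j^+-E_0)^l-2(\mu_j-E_0)^l\Bigr)
\end{equation}
with universal constants $c_l\neq0$ and universal polynomials $P_l$ without constant term, $P_1=0$.
\end{Theorem}

\begin{Lemma}\label{inverse}
Let $b:[E_0,\infty)\to[0,1]$ be measurable with $M_r:=\int(1+E-E_0)^rb(E)\,dE<\infty$. Then there is an even $q\in C_b^r(\R)$ with
\begin{equation}\label{g}
g(\lambda)=\frac1{2\sqrt{E_0-\lambda}}\exp\Bigl(\frac12\int_{E_0}^\infty\frac{b(E)}{E-\lambda}\,dE\Bigr).
\end{equation}
The norm $\|q-E_0\|_{C^r}$ has a bound depending only on $r$ and $M_r$, which tends to $0$ with $M_r$.
\end{Lemma}

\begin{proof}
Cut $[E_0,E_0+n]$ into cells of length $1/n$. In each cell $Q$ with $\int_Qb>0$ take the interval of length $\int_Qb$ that starts at the left end of $Q$, and shrink it about its midpoint by the factor $1-1/n$. Let $S_n$ be the union of these intervals. Then $\int_{S_n}(E-E_0)^l\,dE\leq M_r$ for $0\leq l\leq r$, and $\int_{S_n}(E-\lambda)^{-1}dE\to\int b(E)(E-\lambda)^{-1}dE$ for $\lambda<E_0$.

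Let $q_n$ be the potential of Theorem~\ref{finitegap} whose gaps are the components of $S_n$. It satisfies \eqref{g} with $b$ replaced by $1_{S_n}$. For $l\leq r+1$ the right-hand side of \eqref{trace} is bounded in modulus by $l\int_{S_n}(E-E_0)^{l-1}dE\leq lM_r$. Induction on $l$ and the inequality $\|v'\|_\infty^2\leq4\|v\|_\infty\|v''\|_\infty$ bound $q_n-E_0$ in $C_b^{2r}\subset C_b^{r+1}$ in the asserted way. A subsequence converges in $C^r_{\mathrm{loc}}$ to an even $q\in C^r_b$. For very negative $\lambda$ the Green's functions satisfy $|G_n(\lambda;0,y)|\leq Ce^{-|y|}$ uniformly in $n$, so that $g_n(\lambda)\to g(\lambda)$ by the resolvent identity. This gives \eqref{g} for such $\lambda$, and then off $[E_0,\infty)$ by analyticity.
\end{proof}

\subsection{Removing the harmonics of $\mc C$}

Put $m=2r+4$, let $\delta\in(0,1)$, and define the closed set
$$
\Sigma=[\omega_0,1]\cup\bigcup_{k\geq3\text{ odd}}k\,\mc C .
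$$
Let $(\psi_n)$ be a smooth partition of unity formed by the integer translates of one function, with $\psi_n\geq0$ supported in $[n-1,n+1]$. With $w_n=\delta(n+1)^{-m}$, mollify at scale $w_n/2$ the indicator function of the $w_n$-neighbourhood of $\Sigma$, and call the result $\chi_n$. Then $B^\circ=\sum_{n\geq0}\psi_n\chi_n$ has values in $[0,1]$ and equals $1$ near $\Sigma$.

Choose also $\vartheta\in C_b^\infty([\omega_0,\infty))$ with $0\leq\vartheta\leq1$ that vanishes exactly on $\Sigma$, and there to infinite order. A rapidly convergent sum of bumps on the complementary intervals will do. For $\nu\geq\omega_0$ define
$$
B=B^\circ\ \text{ for class (Q1)},\qquad B=(1-\vartheta)B^\circ\ \text{ for class (Q2)},\qquad b(\nu^2)=B(\nu).
$$
In both cases $1-B$ vanishes to infinite order on $\Sigma$, and $|B^{(j)}(\nu)|\leq C_{j,\delta}\,\nu^{mj}$.

\begin{Lemma}\label{support}
For every $\beta>0$ there is $C_\beta$, independent of $\delta$, such that for all $n\geq1$
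$$
\bigl|\supp B\cap[n-2,n+2]\cap(1,\infty)\bigr|\leq C_\beta\,\delta^{1/2}n^{\beta-m}.
$$
\end{Lemma}

\begin{proof}
Let $\beta'=\min\{\frac12,\frac\beta{m+1}\}$. Cover $\mc C$ by at most $C(n^{m+1}/\delta)^{\beta'}$ intervals $I\subset[\frac12,1]$ of length at most $\delta n^{-m-1}$. For each $I$ only a bounded number of the intervals $kI$ meet $[n-4,n+4]$, and each of these has length $O(\delta n^{-m})$. The set in question lies within distance $O(\delta n^{-m})$ of their union and the point $1$.
\end{proof}

Consequently $M_r\leq C_r(1-\omega_0)+C\delta^{1/2}$, and $\Sigma\cap(1,\infty)$ is a null set. From now on $q$ is the potential that Lemma~\ref{inverse} assigns to $b$. Taking $\delta$ small proves Remark~\ref{rem}(ii).

Let $v_1,v_2$ solve $Lv=\lambda v$ with $v_1(0)=v_2'(0)=1$ and $v_1'(0)=v_2(0)=0$. Since $q$ is even, the solutions that are square integrable at $\pm\infty$ are $v_1\mp v_2/(2g)$. Hence
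\begin{equation}\label{green}
G(\lambda;x,y)=g\,v_1(x)v_1(y)-\frac{v_2(x)v_2(y)}{4g}-\frac{\sgn(y-x)}2\bigl(v_1(x)v_2(y)-v_2(x)v_1(y)\bigr).
\end{equation}

\begin{Lemma}\label{spectrum}
The number $E_0$ is a simple eigenvalue of $L$. The rest of the spectrum is absolutely continuous and equals the closure of $\{b<1\}\subset(1,\infty)$. For $E>E_0$
\begin{equation}\label{imG}
\Im G(E+i0;x,y)=\cos\Bigl(\frac\pi2b(E)\Bigr)\Bigl(|g|\,v_1(x)v_1(y)+\frac{v_2(x)v_2(y)}{4|g|}\Bigr).
\end{equation}
The potential belongs to (Q1) or (Q2), according to the choice of $B$.
\end{Lemma}

\begin{proof}
As $b=1$ on $[E_0,1]$, formula \eqref{g} shows that $(E_0-\lambda)g(\lambda)$ is analytic and free of zeros in $\C\setminus[1,\infty)$, and positive on $(-\infty,1)$. So the only singularity of \eqref{green} below $1$ is a simple pole at $E_0$ with a residue of rank one. Since $b$ is smooth, $g$ and $1/g$ extend smoothly from the upper half-plane to $(E_0,\infty)$, with $\arg g(E+i0)=\frac\pi2(1+b(E))$. This gives \eqref{imG}, and Stone's formula gives the spectrum.

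For the first choice $B=1$ near $\Sigma$, which proves (Q1). For the second choice $b<1$ a.e.\ on $(1,\infty)$. The Dirichlet operator on $(0,\infty)$ has the Weyl function $-1/(2g)$. Its spectrum is thus $[1,\infty)$, and its spectral density is positive a.e.\ there. By Denisov's theorem \cite{De} (see also \cite{Re}), a bounded, uniformly continuous potential with these two properties tends to $1$ at infinity. This proves (Q2).
\end{proof}

\section{Properties of $L$}\label{sec:L}

Let $J$ be any compact interval. We write $\|\cdot\|$ for the norm in $L^2(J)$ and for the operator norm on this space, and we identify integral operators with their kernels. For $\Im\nu>0$ and $t\geq0$ put
$$
R(\nu)=1_J(L-\nu^2)^{-1}P\,1_J,\qquad K(t)=1_JL^{-1/2}\sin(t\sqrt L)P\,1_J ,
$$
so that $R(\nu)=\int_0^\infty e^{i\nu t}K(t)\,dt$. Fix $s=\frac12+\frac1{8m}$ and $\sigma=\frac1{16m}$.

\begin{Theorem}\label{res}
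$R$ extends continuously to the real axis, where it has the following properties.
\begin{itemize}
\item[(a)] $R:\R\to L^\infty(J\times J)$ is bounded and smooth. Each derivative grows at most polynomially.
\item[(b)] $R\in H^s(\R;L^2(J\times J))$.
\item[(c)] The kernel $R(\nu)$ is symmetric, $R(-\nu)=\overline{R(\nu)}$, and $\nu\Im R(\nu)$ is a non-negative operator. Moreover $\Im R$ vanishes to infinite order on $[0,1]\cup\Sigma$.
\end{itemize}
\end{Theorem}

The proof is given in Section~\ref{sec:res}. For functions on $[0,\infty)$ let $|h|_\sigma=\int_0^\infty(1+t)^\sigma|h(t)|\,dt$. This norm is submultiplicative under convolution. For real $\nu$ define
\begin{equation}\label{Knu}
K_\nu(t)=e^{i\nu t}\Bigl(R(-\nu)-\int_0^te^{-i\nu t'}K(t')\,dt'\Bigr).
\end{equation}
Then $K_\nu(t)$ is smooth in $\nu$, and $\partial_tK_\nu=i\nu K_\nu-K$ with $K_\nu(0)=R(-\nu)$.

\begin{Lemma}\label{decay}
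The function
$$
\kappa(t)=\|K(t)\|+\sum_{k\in\Zo}e^{-|k|/2}\sup_{|\nu|\leq|k|}\bigl(\|K_\nu(t)\|+\|\partial_\nu K_\nu(t)\|\bigr)
$$
satisfies $|\kappa|_\sigma<\infty$.
\end{Lemma}

\begin{proof}
Extend $K$ and $K_\nu$ by zero to $t<0$. The bounded function $K$ has the Fourier transform $R$. By Theorem~\ref{res}(b) and Plancherel's theorem, $(1+t)^s\|K(t)\|$ is square integrable. Since $\sigma<s-\frac12$, we get $\bigl|\|K\|\bigr|_\sigma<\infty$. The Fourier transform of $K_\nu$ is
$$
\widehat K_\nu(\tau)=\frac{R(\tau)-R(-\nu)}{i(\tau+\nu)} .
$$
Split it with a smooth cut-off in $\tau+\nu$. For $|\tau+\nu|\leq2$ it is an average of $-iR'$, which is controlled by (a). For $|\tau+\nu|\geq1$ use (a), (b) and the fact that the cut-off negative powers of $\tau+\nu$ are both elements and multipliers of $H^s$. It follows that $\nu\mapsto\widehat K_\nu\in H^s$ is of class $C^2$, with derivatives bounded by $C(1+|\nu|)^A$. As before, $\bigl|\|\partial_\nu^jK_\nu\|\bigr|_\sigma\leq C(1+|\nu|)^A$ for $j\leq2$. Finally, estimate the supremum over $|\nu|\leq|k|$ by the integral over this interval of the norms of the function and its $\nu$-derivative.
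\end{proof}

\begin{Lemma}\label{compactdata}
If $\mathbf v\in\mc E$ is supported in a bounded interval $I$, then $\|\mathbf v\|_X\leq C_I\|\mathbf v\|_{\mc E}$.
\end{Lemma}

\begin{proof}
Let $v$ solve $v_{tt}+Lv=0$ with data $\mathbf v$. Let $\chi(t)$ be smooth with $\chi=0$ for $t\leq0$ and $\chi=1$ for $t\geq1$. Then $(\partial_t^2+L)(\chi v)=\chi''v+2\chi'v_t=:h$ is bounded in $L^2(\R)$ by $C\|\mathbf v\|_{\mc E}$. By finite speed of propagation $h$ is supported in $J'\times[0,1]$ for a compact interval $J'\supset J$. On $J'$ we have $w_{\mathbf v}(t)=\int_0^1K(t-t')h(t')\,dt'$ for $t\geq1$, where $K$ is formed with $J'$. Now apply Lemma~\ref{decay}.
\end{proof}

\section{Periodic profiles and breathers}\label{sec:prof}

From now on $J$ is the interval from (H1). For a solution $u$ of \eqref{eq} let $y=\langle u,\varphi\rangle$, $\zeta=y-i\dot y/\omega_0$ and $w=Pu$. Then
\begin{equation}\label{system}
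\dot\zeta=i\omega_0\zeta-\frac i{\omega_0}\int_Jf(x,u)\varphi\,dx,\qquad
w(t)=w_{\bu(0)}(t)+\int_0^tK(t-t')f(\cdot,u(t'))\,dt'\ \text{ on }J .
\end{equation}
We look for periodic solutions of this system with the integral started at $t'=-\infty$. They may radiate, and a term $\gamma z$ is added to make up for the loss. Given coefficients $F_k\in L^\infty(J)$, $k\in\Zo$, with $F_{-k}=\overline{F_k}$, a frequency $\omega\in(\frac12,1)$, and $z=ae^{i\theta}$, we put $n_k=\int_JF_k\varphi\,dx$ and
\begin{equation}\label{profile}
\begin{gathered}
F=\sum_kF_ke^{ik\theta},\qquad Z=z+\sum_{k\neq1}\frac{n_ke^{ik\theta}}{\omega_0(\omega_0-k\omega)},\\
W=\sum_kR(-k\omega)F_ke^{ik\theta},\qquad U=\varphi\Re Z+W .
\end{gathered}
\end{equation}

\begin{Lemma}\label{family}
There are $a_1>0$ and $C^1$-functions $\omega(a)\in(\frac12,1)$, $\gamma(a)\in\R$ and $F_k(a)$ of $a\in[0,a_1]$ such that the functions \eqref{profile} of $z$ satisfy
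\begin{gather}
F(z)=f(\cdot,U(z)),\qquad \omega\,\partial_\theta Z=i\omega_0Z-\frac i{\omega_0}\int_JF\varphi\,dx+\gamma z,\label{profeq}\\
\|F_k\|_{L^\infty}+a\|\partial_aF_k\|_{L^\infty}\leq Ca^3e^{-|k|}.\label{Fk}
\end{gather}
The function $\omega$ is strictly monotone, and $\omega(a)=\omega_0-\frac{3a^2}{8\omega_0}\int\Gamma_1\varphi^4\,dx+O(a^4)$.
\end{Lemma}

\begin{proof}
Let $Y_\rho$ be the Banach algebra of real functions $v=\sum_{k\in\Z}v_k(x)e^{ik\theta}$ with norm $\sum_ke^{\rho|k|}\|v_k\|_{L^\infty(J)}$. We work in the subspace of odd harmonics, which $f$ preserves. Write \eqref{profile} as $U=a\varphi\cos\theta+\mc K(\omega)F$. By Theorem~\ref{res}(a) the linear map $\mc K(\omega)$ is bounded on $Y_\rho$, uniformly for $\omega$ near $\omega_0$. It depends smoothly on $\omega$ as a map from $Y_\rho$ to $Y_{\rho'}$ if $\rho'<\rho$.

Put $\alpha=a^2$, $U=a\tilde U$ and $f_\alpha(v)=\sum_j\alpha^{j-1}\Gamma_jv^{2j+1}$. The first equation in \eqref{profeq} becomes
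\begin{equation}\label{fixed}
\tilde U=\varphi\cos\theta+\alpha\,\mc K(\omega)f_\alpha(\tilde U),\qquad F=a^3f_\alpha(\tilde U).
\end{equation}
For small $|\alpha|$ the contraction principle solves it in a fixed ball of $Y_3$. By Lemma~\ref{C1} the solution is a $C^1$-function of $(\alpha,\omega)$ with values in $Y_1$.

The harmonics $k\neq1$ of the second equation in \eqref{profeq} hold by the definition of $Z$. With $n_1=a^3\tilde n_1(\alpha,\omega)$, the first harmonic reads
\begin{equation}\label{first}
\omega-\omega_0+i\gamma=-\frac{n_1}{\omega_0a}=-\frac\alpha{\omega_0}\tilde n_1(\alpha,\omega),\qquad\text{where }\ \tilde n_1(0,\omega)=\frac38\int\Gamma_1\varphi^4\,dx .
\end{equation}
The implicit function theorem solves the real part for $\omega$ as a $C^1$-function of $\alpha$. Its derivative at $\alpha=0$ is not zero by (H2). The imaginary part defines $\gamma$.
\end{proof}

In particular $Z$ is of class $C^1$ on the disc $|z|\leq a_1$, with $Z(z)=z+O(a^3)$ and $DZ(z)=\mathrm{Id}+O(a^2)$. We call $p(a)=a\gamma(a)$ the \emph{loss rate}, and we define $\mc B=\{a\in[0,a_1]:p(a)=0\}$.

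\begin{Lemma}\label{loss}
We have
\begin{equation}\label{power}
\omega_0\,a\,p(a)=\sum_{k\in\Zo}k\,\bigl\langle\Im R(k\omega)F_k,F_k\bigr\rangle ,
\end{equation}
and every term on the right is non-negative. For each $N$ there is $C_N$ such that
\begin{equation}\label{flat}
0\leq p(a)\leq C_N|a-a_*|^N\quad\text{for all }a\in[0,a_1],\ a_*\in\mc A .
\end{equation}
In particular $\mc A\subset\mc B$.
\end{Lemma}

\begin{proof}
The function $\int_JF\,\partial_\theta U\,dx=\int_Jf(x,U)\,\partial_\theta U\,dx$ is a $\theta$-derivative, so its mean over $\theta$ vanishes. Let $Z_k$ be the Fourier coefficients of $Z$. The part $\varphi\Re Z$ of $U$ contributes $\Re\sum_kikZ_k\overline{n_k}$ to this mean. For $k\neq1$ the number $Z_k\overline{n_k}$ is real, so by \eqref{first} the contribution is $a\Im n_1=-\omega_0a^2\gamma$. The part $W$ contributes $\Re\sum_kik\langle R(-k\omega)F_k,F_k\rangle$. By Theorem~\ref{res}(c) this is the right-hand side of \eqref{power}, and its terms are non-negative.

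If $a_*\in\mc A$, then $\Im R$ vanishes to infinite order at all points $k\omega(a_*)$, $k\in\Zo$. Taylor's formula and Theorem~\ref{res}(a) give $\|\Im R(k\omega(a))\|\leq C|k|^A|a-a_*|^N$, with $C$ and $A$ independent of $k$, $a$ and $a_*$. Together with \eqref{Fk} this proves \eqref{flat}.
\end{proof}

\begin{Lemma}\label{breather}
Let $a\in\mc B\setminus\{0\}$ and $\omega=\omega(a)$. There is a breather $U_a$ as in Theorem~\ref{main}(i). It satisfies $U_a(t)=U(ae^{i\omega t})$ on $J$, and its $\zeta$-component is $Z(ae^{i\omega t})$.
\end{Lemma}

\begin{proof}
Extend $F_k$ by zero. In the variable $\nu=\sqrt E$ the spectral measure of $PF_k$ is $\frac2\pi\nu h_k(\nu)\,d\nu$, where $h_k(\nu)=\langle\Im R(\nu)F_k,F_k\rangle\geq0$. By \eqref{power} we have $h_k(|k|\omega)=0$, and this zero is a minimum. Hence
$$
h_k(\nu)\leq C|k|^A\|F_k\|^2(\nu-|k|\omega)^2\quad\text{for }\bigl|\nu-|k|\omega\bigr|\leq\tfrac14 .
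$$
By the spectral theorem $W_k=(L-k^2\omega^2)^{-1}PF_k$ exists in $H^2(\R)$, with norm at most $C|k|^Aa^3e^{-|k|}$. By dominated convergence it is the limit of $(L-\nu^2)^{-1}PF_k$ as $\nu\to-k\omega$ vertically from above. So $W_k=R(-k\omega)F_k$ on $J$. Put
$$
U_a(t)=\varphi\Re Z(ae^{i\omega t})+\sum_kW_ke^{ik\omega t}.
$$
Then $U_a(t)=U(ae^{i\omega t})$ on $J$, and thus $f(\cdot,U_a)=F$. The sum solves $w_{tt}+Lw=PF$. Since $\gamma=0$, the function $Z(ae^{i\omega t})$ solves the first equation of \eqref{system} by \eqref{profeq}. So $U_a$ solves \eqref{eq}.
\end{proof}

\section{The evolution of the amplitude}\label{sec:dyn}

Let $u$ be a solution with $\|\bu(0)\|_X\leq\eps\leq\eps_0$. Constants will not depend on $u$ or $\eps$, and $\eps_0$ will be decreased finitely often. Conservation of energy gives $\|u(t)\|_{L^\infty}+|\zeta(t)|\leq C\eps$. We may therefore define
$$
z(t)=Z^{-1}(\zeta(t)),\quad a(t)=|z(t)|,\quad e(t)=\dot z-i\omega(a)z,\quad \xi(t)=u(t)-U(z(t))\ \text{ on }J .
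$$
Then $a\leq C\eps$ and $\xi=w-W(z)$. We abbreviate $p(a(t))$ by $p$. The wave left behind by the profile $z=ae^{i\theta}$, at time $t$ after its source is switched off, is
$$
\mc W(z,t)=\sum_{k\in\Zo}K_{k\omega(a)}(t)F_k(a)e^{ik\theta}.
$$
By \eqref{Knu}, \eqref{Fk} and Lemma~\ref{decay} this is a $C^1$-function with
\begin{equation}\label{memory}
\begin{gathered}
\mc W(z,0)=W(z),\qquad\partial_t\mc W=\omega\,\partial_\theta\mc W-K(t)F(z),\\
\|\mc W(z,t)\|\leq Ca^3\kappa(t),\qquad\|D_z\mc W(z,t)\|\leq Ca^2\kappa(t).
\end{gathered}
\end{equation}
The initial mismatch is measured by
$$
h_0(t)=\|w_{\bu(0)}(t)-\mc W(z(0),t)\|,\qquad |h_0|_\sigma\leq C\eps .
$$

\begin{Lemma}\label{modulation}
There are a constant $C_1$ and functions $h_1,\kappa_1\geq0$ with $|h_1|_\sigma\leq2|h_0|_\sigma$ and $|\kappa_1|_\sigma\leq1$ such that for a.e.\ $t\geq0$
\begin{equation}\label{mod}
\|\xi\|\leq h_1+\kappa_1*p,\qquad|e|\leq2p+\|\xi\|,\qquad|\dot a+p|\leq C_1\eps^2(p+\|\xi\|).
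\end{equation}
\end{Lemma}

\begin{proof}
Differentiate $\zeta=Z(z)$ and use \eqref{system}, \eqref{profeq} and $\partial_\theta Z=DZ(z)[iz]$. This gives
$$
DZ(z)[e]=-\gamma z-\frac i{\omega_0}\int_J\bigl(f(x,u)-F(z)\bigr)\varphi\,dx .
$$
We have $\|f(\cdot,u)-F(z)\|\leq C\eps^2\|\xi\|$ and $DZ=\mathrm{Id}+O(\eps^2)$. Hence $|e+\gamma z|\leq C_1\eps^2(p+\|\xi\|)$, which implies the second inequality in \eqref{mod}. It also implies the third, since $\dot a=\Re(\bar ze)/a$ where $a>0$, and $\dot a=p=0$ a.e.\ where $a=0$.

By \eqref{memory},
$$
\frac d{dt'}\mc W(z(t'),t-t')=K(t-t')F(z(t'))+D_z\mc W(z(t'),t-t')[e(t')].
$$
Integrate over $[0,t]$ and subtract the result from the second equation of \eqref{system}:
\begin{equation}\label{duhamel}
\begin{split}
\xi(t)=w_{\bu(0)}(t)-\mc W(z(0),t)&+\int_0^tK(t-t')\bigl(f(\cdot,u)-F(z)\bigr)(t')\,dt'\\
&-\int_0^tD_z\mc W(z(t'),t-t')[e(t')]\,dt' .
\end{split}
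\end{equation}
Thus $\|\xi\|\leq h_0+C\eps^2\kappa*(\|\xi\|+p)$. Let $\kappa_1$ be the sum of all convolution powers of $C\eps^2\kappa$ of order at least one. Then $|\kappa_1|_\sigma\leq1$ for small $\eps_0$. Iterating the inequality gives the first claim with $h_1=h_0+\kappa_1*h_0$.
\end{proof}

The next quantity bounds the push on the amplitude that is still to come from the data and from the radiation emitted so far. With $\bar\kappa(t)=\int_t^\infty\kappa_1\leq(1+t)^{-\sigma}$ define
\begin{equation}\label{M}
M(t)=C_1\eps^2\Bigl(\int_t^\infty h_1(t')\,dt'+\int_0^t\bar\kappa(t-t')\,p(a(t'))\,dt'\Bigr),\qquad M_0=2C_1\eps^2|h_0|_\sigma .
\end{equation}
Note that $M(0)\leq M_0\leq C\eps^3$.

\begin{Lemma}\label{monotone}
For a.e.\ $t\geq0$
\begin{equation}\label{mono}
\frac d{dt}(a+M)\leq-\frac p2,\qquad\frac d{dt}(a-M)\geq-2p .
\end{equation}
Consequently $a(t)\leq a(0)+M_0$,
\begin{equation}\label{L1}
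\int_0^\infty p\,dt\leq2\Bigl(a(0)+M_0-\inf_{t\geq0}a(t)\Bigr),\qquad\int_0^\infty\|\xi\|\,dt\leq2|h_0|_\sigma+\int_0^\infty p\,dt,
\end{equation}
and $a(t)$ converges to a limit $a_\infty\in\mc B$.
\end{Lemma}

\begin{proof}
We have $\dot M=C_1\eps^2(\bar\kappa(0)p-h_1-\kappa_1*p)$. Together with \eqref{mod} this gives \eqref{mono} as soon as $4C_1\eps_0^2\leq1$. Integrating \eqref{mono} and \eqref{mod} yields the bound on $a$ and \eqref{L1}. By \eqref{mod} the derivative $\dot a$ is then integrable, so $a(t)$ converges. Since $p$ is continuous in $a$ and integrable in time, $p(a_\infty)=0$.
\end{proof}

We come to the central step: the amplitude cannot cross a point of $\mc A$.

\begin{Theorem}\label{barrier}
If $a_*\in\mc A$ and $a(0)-a_*>16M_0$, then $a(t)>a_*$ for all $t\geq0$.
\end{Theorem}

\begin{proof}
Fix an integer $N\geq1+1/\sigma$. Put $d=a-a_*$ and $D=d-M$. Then $D(0)>15M_0\geq M(0)$. It suffices to show that $M<D$ for all times. Suppose that $T$ is the first time with $M(T)=D(T)$. On $[0,T]$ we have
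$$
0\leq M\leq D,\qquad 0\leq d\leq2D,\qquad d+M\leq3D .
$$

\emph{Step 1: $D$ decreases slowly.} By \eqref{mono} and \eqref{flat}, $\dot D\geq-CD^N$ on $[0,T]$. So $D$ stays positive there and $\frac d{dt}D^{1-N}\leq C_2$, where $C_2$ does not depend on $a_*$. With $\tau=D(T)^{1-N}/(2C_2)$ it follows that
\begin{equation}\label{slow}
D(t)\leq2D(T)\quad\text{for }\max\{0,T-\tau\}\leq t\leq T .
\end{equation}
Since $\sigma(N-1)\geq1$ and $D\leq1$, we also have $(1+\tau)^{-\sigma}\leq C_3D(T)$.

\emph{Step 2: the emitted radiation.} The first inequality in \eqref{mono} gives $\int_t^Tp\leq2(d+M)(t)\leq6D(t)$ for $0\leq t\leq T$. Split the second integral in \eqref{M} at $\max\{0,T-\tau\}$. On the recent part use $\bar\kappa\leq1$ and \eqref{slow}, and on the remote part use $\bar\kappa\leq(1+\tau)^{-\sigma}$. This yields
$$
\int_0^T\bar\kappa(T-t')\,p\,dt'\leq12D(T)+6D(0)\,C_3D(T)\leq CD(T).
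$$

\emph{Step 3: the data.} We have $C_1\eps^2\int_T^\infty h_1\leq M_0(1+T)^{-\sigma}$. If $T\leq\tau$, this is at most $\frac1{15}D(0)\leq\frac2{15}D(T)$ by \eqref{slow}. If $T>\tau$, it is at most $C_3M_0D(T)\leq C\eps^3D(T)$.

Altogether $M(T)\leq(\frac2{15}+C\eps^2)D(T)<D(T)$ for small $\eps_0$, a contradiction.
\end{proof}

To pass from the interval $J$ to the whole line we use the following lemma, which is proved in the Appendix. Quantities that belong to $u_n$ carry the index $n$.

\begin{Lemma}\label{limit}
Let $u_n$ be solutions with $\|\bu_n(0)\|_X\leq\eps_0$, let $t_n\to\infty$ and $a\in\mc B$. Assume that $a_n(t_n)\to a$ and $\int_{t_n-T}^{t_n+T}(p_n+\|\xi_n\|)\,dt\to0$ for every $T>0$. Then there is $\tau$ such that, along a subsequence, $\bu_n(t_n)\rightharpoonup\bU_a(\tau)$ in $\mc E$ and $u_n(t_n)\to U_a(\tau)$ locally uniformly.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
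The properties of $q$ are in Lemma~\ref{spectrum}, and (i) is Lemma~\ref{breather}.

(iii) Lemma~\ref{monotone} provides $a_\infty$. It also shows that Lemma~\ref{limit} applies to $u_n=u$ and any sequence $t_n\to\infty$, which proves the convergence. Since $a(0)=a_0+O(\eps^3)$ and $M_0\leq C\eps^3$, the bounds on $a_\infty$ follow from Lemma~\ref{monotone} and Theorem~\ref{barrier}.

(ii) Formula \eqref{duhamel} only requires smallness in $\mc E$. For $u=U_a$ we have $z(0)=a$, $\xi=0$ and $e=0$, so it gives $w_{\bU_a(0)}(t)=\mc W(a,t)$ on $J$. Hence $\|\bU_a(0)\|_X\leq Ca$, which is less than $\eps_0$ for small $a$.

Let $\bu_n(0)\to\bU_a(0)$ in $X$. Then $z_n(0)\to a$, and \eqref{memory} shows that
$$
|h_{0,n}|_\sigma\leq\|\bu_n(0)-\bU_a(0)\|_X+C|z_n(0)-a|\to0 .
$$
Thus $M_{0,n}\to0$. If $a_*\in\mc A$ and $a_*<a$, then Theorem~\ref{barrier} and Lemma~\ref{monotone} give, for large $n$,
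$$
a_*<a_n(t)\leq a_n(0)+M_{0,n}\quad\text{for all }t\geq0 .
$$
By assumption $a_*$ can be taken arbitrarily close to $a$. Therefore $\sup_{t\geq0}|a_n(t)-a|\to0$, and by \eqref{L1} also $\int_0^\infty(p_n+\|\xi_n\|)\,dt\to0$.

If $U_a$ were not orbitally stable, we could choose $u_n$ as above and $t_n\geq0$ such that the distance in $\mc E$ from $\bu_n(t_n)$ to the orbit of $\bU_a$ stays bounded away from $0$. Continuous dependence on the data forces $t_n\to\infty$. By Lemma~\ref{limit} we may assume that $\bu_n(t_n)\rightharpoonup\bU_a(\tau)$. The conserved energies of $u_n$ converge to that of $U_a$. Their nonlinear parts at time $t_n$ converge as well, because $J$ is compact. So the quadratic parts $\frac12\int(u_t^2+u_x^2+qu^2)\,dx$ converge. As $L\geq\omega_0^2$, they define an equivalent Hilbert norm on $\mc E$. Hence $\bu_n(t_n)\to\bU_a(\tau)$ strongly, a contradiction.
\end{proof}

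\begin{proof}[Proof of Corollary~\ref{cor}]
At scale $h$ the two parts of \eqref{cantor} are covered by $\exp(O(\sqrt{\log1/h}))$ and $O(\log^2(1/h))$ intervals, so $\mc C$ is thin. A point of the first part whose digits $d_j$ are not eventually constant is a limit of points of $\mc C$ from both sides. Every one-sided neighbourhood of $\omega_0$ contains uncountably many such points, and Theorem~\ref{main}(ii) applies to the corresponding amplitudes. By the expansion of $\omega(a)$, the second part of \eqref{cantor} yields a sequence in $\mc A$ that decreases to $0$ and whose consecutive ratios tend to $1$. The remaining claims now follow from Theorem~\ref{main}(iii).
\end{proof}

\section{Proof of the resolvent estimates}\label{sec:res}

This section contains the proof of Theorem~\ref{res}. The kernel of $R(\nu)$ is
$$
G(\nu^2;x,y)-\frac{\varphi(x)\varphi(y)}{E_0-\nu^2}.
$$
By \eqref{green} and the proof of Lemma~\ref{spectrum} it extends smoothly to all real $\nu$, the poles at $\pm\omega_0$ being removed. Part (c) follows from \eqref{imG}, since $\cos(\frac\pi2B)$ vanishes to infinite order on $\Sigma$. It remains to estimate $R$ on $[n-1,n+1]$ for $n\geq4$. The subtracted rank-one term is harmless there. Constants may now depend on $\delta$ and $J$.

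\smallskip

\emph{Step 1: separating the nearby part of $B$.} Let $\psi$ be a smooth cut-off with values in $[0,1]$, supported in $[-2,2]$ and equal to $1$ on $[-\frac32,\frac32]$. Put
$$
B_n=B\,\psi(\cdot-n),\qquad\Phi_n(\nu)=\frac12\int\frac{B_n(\nu')}{\nu'-\nu-i0}\,d\nu' .
$$
The exponent in \eqref{g} at $\lambda=\nu^2+i0$ equals
$$
\frac12\int B(\nu')\Bigl(\frac1{\nu'-\nu-i0}+\frac1{\nu'+\nu}\Bigr)d\nu' .
$$
Since $B$ is integrable, on $[n-1,n+1]$ we get $g=\nu^{-1}e^{\Phi_n}H_n$, where $H_n$ and $1/H_n$ are bounded with all derivatives, uniformly in $n$. By the Volterra equations for $v_1$ and $v_2$, the functions $v_1(x)$ and $\nu v_2(x)$ are bounded for $x\in J$, $\Re\nu\geq1$ and $|\Im\nu|\leq1$. Cauchy's estimates bound their $\nu$-derivatives on the real axis. Hence \eqref{green} gives
\begin{equation}\label{split}
R(\nu)=n^{-1}\bigl(e^{\Phi_n}A_n^++e^{-\Phi_n}A_n^-+A_n^0\bigr)\quad\text{on }[n-1,n+1],
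\end{equation}
where $A_n^\pm$, $A_n^0$ and all their $\nu$-derivatives are bounded in $L^\infty(J\times J)$, uniformly in $n$.

\smallskip

\emph{Step 2: pointwise bounds.} Take $\beta=\frac1{12}$. By Lemma~\ref{support} we have $|\supp B_n|\leq Cn^{\beta-m}$, and by construction $|B_n'|\leq Cn^m$. Split the integral for $\Phi_n$ at $|\nu'-\nu|=n^{-m}$. The inner part is bounded by a constant. The outer part is largest when the support of $B_n$ is as close to $\nu$ as possible. So for all real $\nu$
$$
|\Phi_n(\nu)|\leq C+\log\bigl(1+n^m|\supp B_n|\bigr)\leq C+\beta\log n .
$$
Thus $e^{|\Phi_n|}\leq Cn^\beta$. The Hilbert transform is bounded on all Sobolev spaces over $L^2$, and therefore $\|\Phi_n^{(j)}\|_{L^\infty}\leq C\|B_n\|_{H^{j+1}}\leq C_jn^{m(j+1)}$. In view of \eqref{split} this proves (a).

\smallskip

\emph{Step 3: the Sobolev bound.} In the same way $\|\Phi_n\|_{L^2}\leq Cn^{(\beta-m)/2}$ and $\|\Phi_n'\|_{L^2}\leq Cn^{(\beta+m)/2}$. With Step 2 we obtain
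$$
\|e^{\pm\Phi_n}-1\|_{L^2(\R)}\leq Cn^{(3\beta-m)/2},\qquad\|e^{\pm\Phi_n}-1\|_{H^1(\R)}\leq Cn^{(3\beta+m)/2}.
$$
Interpolation gives
$$
\|e^{\pm\Phi_n}-1\|_{H^s(\R)}\leq Cn^{3\beta/2+m(s-1/2)}=Cn^{1/4}.
$$
By \eqref{split}, $\|\psi_nR\|_{H^s}\leq Cn^{-3/4}$ for the partition of unity $(\psi_n)$ of Section~\ref{sec:pot}. Negative $n$ are covered by the symmetry in (c). Since $\|R\|_{H^s}^2\leq C\sum_n\|\psi_nR\|_{H^s}^2$, part (b) follows.\qed

\section{Appendix}

\begin{Lemma}\label{C1}
For small $|\alpha|$ and $\omega$ near $\omega_0$, the solution $\tilde U\in Y_3$ of \eqref{fixed} is a $C^1$-function of $(\alpha,\omega)$ with values in $Y_1$.
\end{Lemma}

\begin{proof}
Let $\tilde U$ and $\tilde U'$ belong to the parameters $(\alpha,\omega)$ and $(\alpha',\omega')$. Write $f_{\alpha'}(\tilde U')-f_{\alpha'}(\tilde U)=Q\,(\tilde U'-\tilde U)$, where $Q$ is bounded in the algebra $Y_3$. Then
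$$
\bigl(1-\alpha'\mc K(\omega')Q\bigr)(\tilde U'-\tilde U)=\alpha'\mc K(\omega')f_{\alpha'}(\tilde U)-\alpha\,\mc K(\omega)f_\alpha(\tilde U).
$$
The operator on the left has a uniformly bounded inverse on $Y_1$ and on $Y_2$. The right-hand side is a smooth function of $(\alpha',\omega')$ with values in $Y_2$. So $\tilde U$ is Lipschitz continuous in $Y_2$. Since $\mc K(\omega)$ is strongly continuous on $Y_1$, the inverse converges strongly on $Y_1$ as $(\alpha',\omega')\to(\alpha,\omega)$. Dividing by the increment shows that the partial derivatives exist in $Y_1$, and the resulting formula shows that they are continuous.
\end{proof}

\subsection*{Proof of Lemma~\ref{limit}}

Write $\omega=\omega(a)$. Along a subsequence $z_n(t_n)\to ae^{i\omega\tau}$ for some $\tau$. We have $\dot z_n=i\omega(|z_n|)z_n+e_n$, and $e_n(t_n+\cdot)\to0$ in $L^1_{\mathrm{loc}}(\R)$ by \eqref{mod}. Hence $z_n(t_n+t)\to ae^{i\omega(\tau+t)}$ locally uniformly in $t\in\R$.

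The functions $\bu_n(t_n+\cdot)$ are uniformly bounded in $\mc E$, and $\partial_t^2u_n$ is bounded in $H^{-1}(\R)$. By the Arzel\`a--Ascoli theorem a further subsequence of $u_n(t_n+\cdot)$ converges locally uniformly on $\R^2$ to a solution $v$ of \eqref{eq}, and $\bu_n(t_n)\rightharpoonup(v(0),v_t(0))$ in $\mc E$. Since $\xi_n(t_n+\cdot)\to0$ in $L^1_{\mathrm{loc}}(\R;L^2(J))$, Lemma~\ref{breather} shows that $v=U_a(\tau+\cdot)$ on $J\times\R$.

As $f$ vanishes for $x\notin J$, the difference $h=v-U_a(\tau+\cdot)$ solves $h_{tt}-h_{xx}+qh=0$ on $\R^2$ and vanishes on the strip $J\times\R$. This equation is also hyperbolic with $x$ as the evolution variable. Uniqueness for the Cauchy problem in $x$, applied after mollifying in $t$, gives $h=0$.\qed

\begin{thebibliography}{99}

\bibitem{AM} M.~A. Alejo and C.~Mu\~noz, Nonlinear stability of mKdV breathers, Comm. Math. Phys. 324 (2013), 233--262.

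\bibitem{Ba} D.~Bambusi, Asymptotic stability of breathers in some Hamiltonian networks of weakly coupled oscillators, Comm. Math. Phys. 324 (2013), 515--547.

\bibitem{BC} D.~Bambusi and S.~Cuccagna, On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential, Amer. J. Math. 133 (2011), 1421--1468.

\bibitem{BCLS} C.~Blank, M.~Chirilus-Bruckner, V.~Lescarret and G.~Schneider, Breather solutions in periodic media, Comm. Math. Phys. 302 (2011), 815--841.

\bibitem{CCK} M.~Chirilus-Bruckner, J.~Cuevas-Maraver and P.~G. Kevrekidis, Stability of breathers for a periodic Klein--Gordon equation, Entropy 26 (2024), 756.

\bibitem{CW} M.~Chirilus-Bruckner and C.~E. Wayne, Inverse spectral theory for uniformly open gaps in a weighted Sturm--Liouville problem, J. Math. Anal. Appl. 427 (2015), 1168--1189.

\bibitem{Cr} W.~Craig, The trace formula for Schr\"odinger operators on the line, Comm. Math. Phys. 126 (1989), 379--407.

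\bibitem{CM} S.~Cuccagna and M.~Maeda, Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation, Ann. PDE 7 (2021), Paper No.~16.

\bibitem{De} S.~A. Denisov, On the continuous analog of Rakhmanov's theorem for orthogonal polynomials, J. Funct. Anal. 198 (2003), 465--480.

\bibitem{Dz} J.~Denzler, Nonpersistence of breather families for the perturbed sine Gordon equation, Comm. Math. Phys. 158 (1993), 397--430.

\bibitem{FFGR} G.~Fodor, P.~Forg\'acs, P.~Grandcl\'ement and I.~R\'acz, Oscillons and quasibreathers in the $\phi^4$ Klein--Gordon model, Phys. Rev. D 74 (2006), 124003.

\bibitem{GH} F.~Gesztesy and H.~Holden, Soliton Equations and Their Algebro-Geometric Solutions, Vol.~I, Cambridge University Press, 2003.

\bibitem{HOR} J.~Henninger, S.~Ohrem and W.~Reichel, Breather solutions for semilinear wave equations, arXiv:2505.13336.

\bibitem{HR} A.~Hirsch and W.~Reichel, Real-valued, time-periodic localized weak solutions for a semilinear wave equation with periodic potentials, Nonlinearity 32 (2019), 1408--1439; arXiv:1709.08443.

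\bibitem{KK} A.~Komech and A.~Komech, Global attraction to solitary waves for Klein--Gordon equation with mean field interaction, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 855--868.

\bibitem{KMM} M.~Kowalczyk, Y.~Martel and C.~Mu\~noz, Nonexistence of small, odd breathers for a class of nonlinear wave equations, Lett. Math. Phys. 107 (2017), 921--931.

\bibitem{Le} B.~M. Levitan, Inverse Sturm--Liouville Problems, VNU Science Press, Utrecht, 1987.

\bibitem{MRS} D.~Maier, W.~Reichel and G.~Schneider, Breather solutions for a semilinear Klein--Gordon equation on a periodic metric graph, J. Math. Anal. Appl. 528 (2023), 127520.

\bibitem{MS} R.~Mandel and D.~Scheider, Variational methods for breather solutions of nonlinear wave equations, Nonlinearity 34 (2021), 3618--3640.

\bibitem{Ma} V.~A. Marchenko, The Cauchy problem for the KdV equation with non-decreasing initial data, in: What Is Integrability?, Springer, Berlin, 1991, 273--318.

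\bibitem{MP} C.~Mu\~noz and J.~M. Palacios, Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019), 977--1034.

\bibitem{Re} C.~Remling, The absolutely continuous spectrum of one-dimensional Schr\"odinger operators, Math. Phys. Anal. Geom. 10 (2007), 359--373.

\bibitem{Si} I.~M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem{SW} A.~Soffer and M.~I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999), 9--74.

\end{thebibliography}

\end{document}
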